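# Half-delocalization from fractal sets and sharp control of eigenfunctions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dyatlov, Jin and Nonnenmacher proved that a semiclassical measure on an Anosov surface cannot give full mass to a proper closed invariant set. We prove that it gives such a set mass at most 1/2, where mass is weighted by the Lyapunov exponent. Hence at least half of the weighted mass is carried by fully supported ergodic components. We also find the optimal constant in the remainder of their control estimate. The proof applies to general Hamiltonians and to a class of higher-dimensional manifolds that includes open sets of metrics of variable curvature.

## 1. Introduction

Let $M$ be a compact connected surface whose geodesic flow $\varphi_t$ on $S^*M$ is Anosov. Let $\mu$ be a semiclassical measure of Laplace eigenfunctions. Put
$$\lambda(\rho)=T^{-1}\log\big|d\varphi_T|_{E^u(\rho)}\big|,\qquad \mu_\lambda=\frac{\lambda\,\mu}{\int\lambda\,d\mu},$$
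with $T$ so large that $\lambda>0$. The integral of $\lambda$ over an invariant set equals that of the positive Lyapunov exponent. In constant curvature we can take $\lambda$ constant, and then $\mu_\lambda=\mu$.

For a compact invariant set $K$, let $\lambda_{\min}(K)$ be the minimum of $\int\lambda\,d\nu$ over invariant probability measures $\nu$ on $K$, with $\lambda_{\min}(\emptyset)=\infty$.

### Known results

**Entropy.** Following Anantharaman [A], the bound $h_{KS}(\mu)\ge\frac12\int\lambda\,d\mu$ was proved by Anantharaman–Nonnenmacher [AN] in constant curvature and by Rivière [R] on Anosov surfaces. It gives $\mu_\lambda(K)\le\frac12$ if $K$ has zero entropy. It gives no bound if $K$ carries a measure whose entropy is at least half its Lyapunov exponent.

**Support.** Dyatlov–Jin [DJ] (constant curvature) and Dyatlov–Jin–Nonnenmacher [DJN] proved that, for $a|_{S^*M}\not\equiv0$ and small $h$,
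$$\|u\|\le C\|\operatorname{Op}_h(a)u\|+C_1\frac{\log(1/h)}{h}\|(-h^2\Delta-1)u\|.\tag{1}$$
Both constants depend on $a$. It follows that $\mu(K)\le1-c_K$ for every closed invariant $K\neq S^*M$, with a small constant $c_K$ depending on $K$. The proofs use the fractal uncertainty principle of Bourgain–Dyatlov [BD].

**Higher dimensions.** On complex hyperbolic quotients (Athreya–Dyatlov–Miller [ADM]) and real hyperbolic manifolds (Kim–Miller [KM], using Cohen [C]), $\operatorname{supp}\mu$ contains the cosphere bundle of a compact totally geodesic submanifold. These results require local symmetry.

See [N] for a recent survey. Further work on entropy for hyperbolic surfaces is announced in [CD].

### New results

**Theorem 1.** *Let $M$ be an Anosov surface.*

*(i) For every semiclassical measure $\mu$ and every closed invariant $K\ne S^*M$,*
$$\mu_\lambda(K)\le\tfrac12 .$$
*The ergodic components of $\mu$ with full support carry $\mu_\lambda$-mass at least $\frac12$.*

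*(ii) For every nonempty open $U\subset S^*M$ there are $C,c>0$ such that, for all semiclassical measures $\mu$ and all $L\geq0$,*
$$\mu_\lambda\Big(\bigcup_{|t|\le L}\varphi_t(U)\Big)\ge\tfrac12-Ce^{-cL}.$$

*(iii) Let $a\in S^0(T^*M)$ with $a|_{S^*M}\not\equiv0$, and let $K_a$ be the union of the orbits in $S^*M$ on which $a$ vanishes identically. Then (1) holds for every*
$$C_1>\frac1{2\pi\lambda_{\min}(K_a)},$$
*with $C$ and the range of $h$ depending on $a$ and $C_1$. The infimum of the constants $C_1$ that work for all such $a$ is exactly $1/(2\pi\lambda_{\min}(S^*M))$.*

Thus the bound $\frac12$, known for sets of zero entropy, holds for all proper closed invariant sets. In particular $\mu(K)\le\max\lambda/(\max\lambda+\min\lambda)$, uniformly in $K$. The results quoted above do not give even one fully supported ergodic component.

For example, on a surface of curvature $-1$, take an invariant measure $\nu$ of entropy greater than $0.99$ without full support. Then $0.51\,\nu+0.49\,\mu_{\rm Liouville}$ has full support and entropy greater than $0.99$, but (i) excludes it.

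Theorem 2 below is more general. It covers Schrödinger operators at Anosov energy levels, an extension suggested in [DJN, §1.1]. It also covers all compact negatively curved locally symmetric spaces, and all metrics $C^2$-close to a complex hyperbolic one.

We do not prove full support on general higher-dimensional manifolds. Nor do we claim that $\frac12$ is attained by Laplace eigenfunctions, although it is attained for quantum cat maps [FND].

### Method

Take an observable supported near $K$. Move it forwards and backwards along each orbit until the expansion is of order $h^{-1/2}$. On the scale $h^{1/2}$, the two resulting symbols become a function of position and a function of momentum, both with porous support. The fractal uncertainty principle, used on a *fixed* range of scales, makes them almost orthogonal. A commutator identity shows that each carries the weighted mass of $K$, so this mass is at most $\frac12$.

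Comparing two times to obtain the bound $\frac12$ goes back to Faure–Nonnenmacher [FN], for periodic orbits of cat maps. Rivière [R] used the unstable Jacobian as a clock. Logarithmic escape functions at scale $h^{1/2}$ appear in [SZ]. Using only the fastest directions is an idea of [DJe] and [ADM]. We do not use the results of [DJ] or [DJN].

## 2. The general theorem

Let $M$ be a compact connected Riemannian manifold of dimension $d$. Let $P$ be a formally self-adjoint semiclassical differential operator of order two, with smooth coefficients polynomial in $h$. Assume that its principal symbol satisfies $p\ge|\xi|^2/C-C$. Put $\Sigma=p^{-1}(0)$ and $\varphi_t=\exp(tH_p)$. The main example is
$$P=\tfrac12(-h^2\Delta-1),\qquad\Sigma=S^*M.$$
Fix a Riemannian metric on $T^*M$. We assume the following on $\mathcal N=\{|p|\le\delta\}$, for some $\delta>0$.

**(H1)** There are a continuous invariant splitting $T_\rho(T^*M)=E^+\oplus E^0\oplus E^-$ with $\dim E^\pm=k\ge1$, a Hölder function $\lambda:\mathcal N\to(0,\infty)$, and $\kappa>0$ with the following property. For $t\ge0$ put $J^\pm_t(\rho)=\exp\int_0^t\lambda(\varphi_{\pm s}\rho)\,ds$. Then, uniformly,
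$$|d\varphi_{\pm t}v|\asymp J_t^\pm|v|\quad(v\in E^\pm),\qquad |d\varphi_{\pm t}v|\le Ce^{-\kappa t}J^\pm_t|v|\quad(v\in E^0).$$

**(H2)** For each sign there is a family of unit-speed $C^1$ curves $\mathbb R\to\mathcal N$ tangent to $E^\pm$, called *fast curves*. Every unit vector of $E^\pm$ is the velocity of one of them. The family is compact under locally uniform $C^1$ convergence. It is invariant under shifts of the parameter and, up to reparametrization, under the flow.

A compact invariant set $K\subset\Sigma$ is **thin** if it contains no fast curve of either sign. For compact $Z\subset\Sigma$ put
$$Z_L=\bigcap_{|t|\le L}\varphi_t(Z),\qquad Z_\infty=\bigcap_{t\in\mathbb R}\varphi_t(Z).$$

Consider sequences $h_n\to0$ and $u_n\in H^2(M)$ with $\|u_n\|=1$ and finite *width*
$$\sigma=\limsup_{n\to\infty} \frac{\log(1/h_n)}{h_n}\|Pu_n\|.$$
A subsequence has a semiclassical measure, which is an invariant probability measure on $\Sigma$ [Z, Chapter 5].

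**Theorem 2.** *Assume (H1) and (H2). In (a) and (b), let $\mu$ be the semiclassical measure of a sequence of width $\sigma$.*

*(a) Let $Z\subset\Sigma$ be compact, with $Z_\infty$ thin. There are $C,c>0$, independent of the sequence, such that for all $L\ge0$*
$$2\int_{Z_L}\lambda\,d\mu\le(1+Ce^{-cL})\int\lambda\,d\mu+\sigma.$$
*In particular, if $\sigma=0$ then $\mu_\lambda(K)\le\frac12$ for every thin $K$.*

*(b) If $K$ is thin and $\mu(K)=1$, then $\sigma\ge\pi\lambda_{\min}(K)$.*

*(c) Let $a\in S^0(T^*M)$, and suppose that $K_a=\{\rho\in\Sigma: a(\varphi_t\rho)=0\text{ for all }t\}$ is thin. For each $C_1>1/(\pi\lambda_{\min}(K_a))$ there are $C,h_0>0$ such that*
$$\|u\|\le C\|\operatorname{Op}_h(a)u\|+C_1\frac{\log(1/h)}h\|Pu\|\qquad(0<h<h_0,\ u\in H^2(M)).$$

### Examples

**One fastest direction.** Suppose that over $\Sigma$ there is a continuous invariant splitting with $\dim E^\pm=1$ such that, for some $T>0$ and at every point,
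$$\big|d\varphi_{\pm T}|_{E^\pm}\big|>2\max\big(1,\|d\varphi_{\pm T}|_{E^0}\|\big).$$
We use standard facts on partially hyperbolic sets [CP]. The splitting extends to $\mathcal N$ for small $\delta$ and is Hölder. It persists, and varies continuously, under $C^1$-small perturbations of $H_p$. The bundles $E^\pm$ are tangent to strong unstable and stable leaves.

Take these leaves as the fast curves, and take $\lambda=T^{-1}\log|d\varphi_T|_{E^+}|$. Then $J_t^+\asymp|d\varphi_t|_{E^+}|$. The corresponding estimate on $E^-$ follows because a symplectic matrix and its inverse have comparable norms. So (H1) and (H2) hold.

**Anosov energy levels.** Suppose that $d=2$ and $\Sigma$ is a connected regular level on which the flow is Anosov. Let $E^0$ be the symplectic complement of $E^u\oplus E^s$. On $E^0$ the flow fixes $H_p$ and preserves $dp$, so it grows at most linearly. The previous example therefore applies.

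The flow preserves a volume, so it is transitive and its weak stable and unstable leaves are dense [P]. An invariant set containing a strong leaf contains a weak leaf. Hence *every closed invariant $K\ne\Sigma$ is thin*.

**Locally symmetric spaces.** Suppose that $M$ is negatively curved and locally symmetric, with minimal curvature $-\kappa_0^2$, and take $P=\frac12(-h^2\Delta-1)$. Let $E^\pm$ correspond to the Jacobi fields proportional to $e^{\pm\kappa_0|\xi|t}$, and put $\lambda=\kappa_0|\xi|$. As fast curves take the horocycles of the totally geodesic planes of curvature $-\kappa_0^2$. Then (H1) and (H2) hold. This includes the quaternionic and octonionic cases.

Call a compact immersed totally geodesic submanifold $N\subset M$ *special* if $\dim N\ge2$ and, when $M$ is complex hyperbolic, $N$ is complex. We allow $N=M$. For real and complex hyperbolic $M$, the orbit closure theorems of [KM] and [ADM, Theorem 3.3] show that a closed invariant set containing a fast curve contains $S^*N$ for some special $N$.

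**Corollary 3.** *(i) Let $M$ be a compact real or complex hyperbolic manifold. If a closed invariant set $K$ contains no $S^*N$ with $N$ special, then $\mu(K)\le\frac12$ for every semiclassical measure of eigenfunctions.*

*(ii) Let $M$ be a compact complex hyperbolic manifold, and let $\Omega\subset M$ be an open set meeting every special submanifold. For every smooth metric sufficiently $C^2$-close to the given one, there is $c>0$ such that all Laplace eigenfunctions satisfy $\|u\|_{L^2(\Omega)}\ge c\|u\|_{L^2(M)}$.*

*Proof.* Part (i) is Theorem 2(a). For (ii), choose $a\in C^\infty(M)$ with $\{a\ne0\}=\Omega$. For the original metric, $K_a$ is thin. It remains thin for nearby metrics: otherwise a limit of fast curves would be a fast curve in the original $K_a$. Apply Theorem 2(c), and use unique continuation for the finitely many remaining eigenspaces. ∎

### Proof of Theorem 1 from Theorem 2

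Part (ii) is (a) with $Z=S^*M\setminus U$. The first claim of (i) is also contained in (a).

Take a countable base $(U_j)$ of nonempty open sets, and put $K_j=(S^*M\setminus U_j)_\infty$. Each finite union of the $K_j$ is closed and invariant, and it misses every dense orbit. So it has $\mu_\lambda$-mass at most $\frac12$. The same bound follows for $\bigcup_jK_j$, the set of points whose orbit is not dense. Almost every point lies in the support of its ergodic component. If its orbit is dense, that support is $S^*M$. This proves (i).

The estimate in (iii) is (c). For optimality we use a result of Eswarathasan–Nonnenmacher [EN, §1]. Let $\gamma$ be a hyperbolic closed orbit on a surface, with exponent $\lambda_\gamma$, and let $C_\gamma>\pi\lambda_\gamma$. Then there are normalized $u_h$ with $\|Pu_h\|\le C_\gamma h/\log(1/h)$ and semiclassical measure $\delta_\gamma$.

Consequently (1) fails if $a|_\gamma=0$ and $C_1<1/(2\pi\lambda_\gamma)$. Periodic measures are dense among invariant probability measures [S], so $\inf_\gamma\lambda_\gamma=\lambda_{\min}(S^*M)$. ∎

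The same quasimodes show that $\pi$ in Theorem 2(b) is optimal.

## 3. Analysis on the scale $h^{1/2}$

Let $\mathcal S$ be the class of functions $b(\rho;h)$ on $T^*M$, defined for small $h$ and supported in a fixed compact set, such that
$$|\nabla^mb|\le C_mh^{-m/2}\qquad(m\ge0).$$
On $\mathbb R^d$ we write $b^w$ for semiclassical Weyl quantization and $B^W$ for Weyl quantization with $h=1$. The operator $b^w$ is unitarily equivalent to $b(h^{1/2}\,\cdot\,)^W$.

Fix finitely many charts in which the volume of $M$ is Lebesgue measure. Choose nonnegative cutoffs $\theta_j,\tilde\theta_j$ supported in them, with $\sum\theta_j^2=1$ and $\tilde\theta_j=1$ near $\operatorname{supp}\theta_j$. Define
$$\operatorname{Op}(b)=\sum_j\theta_j(\tilde\theta_jb)^w\theta_j.$$
For $b\in\mathcal S$ this operator is uniformly bounded, by the Calderón–Vaillancourt theorem. It is self-adjoint if $b$ is real.

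**Lemma 4.** *If $b$ and $H_pb$ belong to $\mathcal S$, then*
$$\tfrac ih[P,\operatorname{Op}(b)]=\operatorname{Op}(H_pb)+O(h^{1/2})_{L^2\to L^2}.$$

*Proof.* Write $\equiv$ for equality up to $O(h^{1/2})$ in norm. On $\mathbb R^d$, let $q$ be a polynomial in $\xi$ with $C_c^\infty$ coefficients. In the Weyl product of $q$ and $b$, the term of order $m$ and the remainder of order $m$ have size $h^{m/2}$ in $S_{1/2}$ [H, Theorem 18.5.5]. Terms of even order cancel in the commutator. Hence
$$q^wb^w\equiv(qb)^w\equiv b^wq^w,\qquad \tfrac ih[q^w,b^w]\equiv(H_qb)^w.\tag{2}$$

Next we check invariance under a volume-preserving change of coordinates $\Psi$. Let $\tilde b$ be the symbol in the new coordinates. Away from the diagonal the kernels are $O(h^\infty)$, since each integration by parts in $\xi$ gains $h^{1/2}$. Near the diagonal put $\bar x=(x+y)/2$ and $A=\int_0^1d\Psi(y+s(x-y))\,ds$. Then $\Psi(x)-\Psi(y)=A(x-y)$, so the pullback of $\tilde b^w$ has phase $(x-y)\cdot\xi$ and amplitude
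$$\tilde b\big(\tfrac12(\Psi(x)+\Psi(y)),A^{-T}\xi\big)\,|\det A|^{-1}.$$

We have $A=d\Psi(\bar x)+O(|x-y|^2)$ and $\frac12(\Psi(x)+\Psi(y))=\Psi(\bar x)+O(|x-y|^2)$. By the first-order Taylor formula for $\tilde b$, this amplitude differs from $b(\bar x,\xi)$ by $\sum_{|\alpha|=2}(x-y)^\alpha c_\alpha$, with $c_\alpha\in h^{-1/2}S_{1/2}$ in the variables $(x,y,\xi)$. Two integrations by parts turn the difference into an amplitude in $h^{1/2}S_{1/2}$. Its operator is $\equiv0$, by Calderón–Vaillancourt.

Together with (2), this shows that $\operatorname{Op}(b')\equiv\tilde\theta_j(b')^w\tilde\theta_j$ for any $b'\in\mathcal S$ supported over $\operatorname{supp}\theta_j$. Finally, (2) and the Leibniz rule give
$$\tfrac ih\big[P,\theta_j(\tilde\theta_jb)^w\theta_j\big]\equiv\tilde\theta_j\big(H_p(\theta_j^2b)\big)^w\tilde\theta_j\equiv\operatorname{Op}\big(H_p(\theta_j^2b)\big).$$
Here the terms of $P$ carrying an extra factor $h$ contribute $O(h^{1/2})$. Sum over $j$. ∎

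The next two lemmas use a localization formula. Fix a real $\phi\in C_c^\infty(\mathbb R^d)$ with $\|\phi\|_2=1$. For $R>0$ put
$$\phi_y(x)=R^{-d/2}\phi\Big(\frac{x-y}R\Big),\qquad \mathcal K_R(\xi)=(2\pi)^{-d}R^d|\hat\phi(R\xi)|^2 .$$
The function $\mathcal K_R$ is an even probability density, and $\int\phi_y(x)\phi_y(x')\,dy=\int e^{i(x-x')\cdot\xi}\mathcal K_R(\xi)\,d\xi$. Thus every bounded operator $A$ satisfies, in the weak sense,
$$\int\phi_yA\phi_y\,dy=\int e^{ix\cdot\xi}Ae^{-ix\cdot\xi}\,\mathcal K_R(\xi)\,d\xi.\tag{3}$$

A **blow-up** of $b\in\mathcal S$ at $\rho_\infty$ is a $C^\infty_{\rm loc}(\mathbb R^{2d})$ limit
$$B(w)=\lim_{n\to\infty}b(\rho_n+h_n^{1/2}w;h_n),\qquad h_n\to0,\quad\rho_n\to\rho_\infty,$$
taken in the canonical coordinates of a chart. All derivatives of $B$ are bounded. By Arzelà–Ascoli, blow-ups of finitely many symbols exist along a common subsequence.

The next lemma is a Gårding inequality in the spirit of the method of limit operators.

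**Lemma 5.** *Let $b\in\mathcal S$ be real-valued or Hermitian matrix-valued. If $B^W\ge0$ for every blow-up $B$ of $b$, then $\operatorname{Op}(b)\ge-o(1)$ as $h\to0$.*

*Proof.* It suffices to show that $B_h^W\ge-o(1)$, where $B_h(w)=(\tilde\theta_jb)(h^{1/2}w)$. The symbols $B_h$ are bounded in $C_b^\infty$.

Fix $R$. For $w=(y,\xi)$ put $T_w=\phi_\xi(D)\phi_y(x)$. By (3) and its Fourier conjugate,
$$\int T_w^*B_h^WT_w\,dw=\big(B_h*(\mathcal K_R\otimes\mathcal K_R)\big)^W=B_h^W+O(1/R),$$
uniformly in $h$. We have $T_w=U_wT_0U_w^*$, where $U_w$ is the unitary phase-space translation by $w$. The kernel of $T_0$ is a Schwartz function. So $T_0=A_1A_2$, where $A_1=(1+|x|^2+|D|^2)^{-1}$ is compact and $A_2$ is Hilbert–Schmidt.

We claim that
$$A_1B_h(\cdot+w)^WA_1\ge-e(h)\quad\text{for all }w,\qquad 0\le e(h)\to0.$$
Otherwise there are $h_n\to0$ and $w_n$ for which the bottom of the spectrum stays below a fixed negative number. Along a subsequence, $B_{h_n}(\cdot+w_n)$ converges locally to a symbol $B$, which is zero or a nonnegative multiple of a blow-up. The Weyl operators are uniformly bounded and converge weakly to $B^W\ge0$. After multiplication by $A_1$ on both sides, they converge in norm. This is a contradiction.

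Since $\int\|A_2U_w^*u\|^2dw=(2\pi)^d\|A_2\|_{HS}^2\|u\|^2$, we obtain $B_h^W\ge-C_Re(h)-C/R$. Let $h\to0$ and then $R\to\infty$. ∎

A set $X\subset\mathbb R^k$ is *$\nu$-porous on lines on scales $[r_0,r_1]$* if every segment of length $r\in[r_0,r_1]$ contains the centre of an open ball of radius $\nu r$ disjoint from $X$.

We use the following case of Cohen's theorem [C, Theorem 1.1], which goes back to [BD] when $k=1$. Suppose that $X\subset[-1,1]^k$ and $Y\subset[-s^{-1},s^{-1}]^k$ are $\nu$-porous on lines on scales $[s,1]$ and $[1,s^{-1}]$ respectively. Then
$$\|1_X(x)1_Y(D)\|\le Cs^\beta,$$
where $C,\beta>0$ depend only on $\nu$ and $k$. We need a version for unbounded sets. For $k=1$ such a version appears in [DJN].

**Lemma 6.** *If closed sets $X,Y\subset\mathbb R^k$ are $\nu$-porous on lines on scales $[R^{-1},R]$, then*
$$1_X(x)+1_Y(D)\le1+CR^{-\beta},$$
*where $C,\beta>0$ depend only on $\nu$ and $k$.*

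*Proof.* Two orthogonal projections satisfy $\|\Pi_1+\Pi_2\|\le1+\|\Pi_1\Pi_2\|$. So it suffices to bound $\|1_X1_Y(D)\|$, and we may assume that $R$ is large.

Let $X',Y'$ be the closed $R^{-1}$-neighbourhoods of $X,Y$. They are $\nu/2$-porous on lines on scales $[R_1^{-1},R_1]$, where $R_1=\nu R/2$. Choose a constant $A_0$ so that $\mathcal K_{A_0}$ has mass at least $\frac12$ in the unit ball. Then $1_{Y'}*\mathcal K_{A_0R}\ge\frac121_Y$. By (3), with windows of size $A_0R$,
$$\|1_Y(D)u\|^2\le2\int\|1_{Y'}(D)\phi_yu\|^2\,dy.$$

Apply this to $u$ supported in $X$. Then repeat the argument with position and frequency exchanged. We get
$$\|1_X1_Y(D)\|\le2\sup_{Q,Q'}\|1_{X'\cap Q}\,1_{Y'\cap Q'}(D)\|,$$
where $Q,Q'$ range over cubes of side $CR$. Split each cube into a bounded number of cubes of side at most $R_1$. After translation and dilation, Cohen's theorem applies to each pair, with $s=R_1^{-2}$. ∎

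## 4. The escape function

Put $\underline\lambda=\min_{\mathcal N}\lambda$. For $0\le s\le t$ we have $J_s^\pm\le e^{-\underline\lambda(t-s)}J_t^\pm$. Since $J^-_t(\varphi_t\rho)=J_t^+(\rho)$, hypothesis (H1) gives $|d\varphi_{\pm t}v|\asymp|v|/J_t^\pm$ on $E^\mp$. After decreasing $\kappa$, we therefore have
$$\|d\varphi_{\pm t}\|\le CJ_t^\pm,\qquad\|d\varphi_{\pm t}|_{E^0\oplus E^\mp}\|\le Ce^{-\kappa t}J^\pm_t.\tag{4}$$

For $v\in E^\pm$ and $v'\in E^\pm\oplus E^0$, invariance of the symplectic form gives
$$\omega(v,v')=\omega(d\varphi_{\mp t}v,d\varphi_{\mp t}v')\longrightarrow0 .$$
So $E^+$ and $E^-$ are isotropic and symplectically orthogonal to $E^0$. The form $\omega$ pairs them nondegenerately, uniformly on $\mathcal N$.

The function $\log J_t^\pm$ need not be smooth. We replace it by a smooth one.

**Lemma 7.** *For $m\ge1$, $t\geq 0$ and smooth $b$, we have on $\mathcal N$*
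$$|\nabla^m(b\circ\varphi_{\pm t})|\le C_m\|b\|_{C^m}(J_t^\pm)^m.\tag{5}$$
*For each $\eta\in(0,1]$ there are functions $\ell_t>0$ and $\tau_t^\pm$, smooth in $(t,\rho)\in[0,\infty)\times\mathcal N$, such that $\ell_t\to\lambda$ uniformly as $t\to\infty$ and*
$$\tau_0^\pm=0,\qquad|\tau_t^\pm-\log J_t^\pm|\le\eta,\qquad(\partial_t\mp H_p)\tau^\pm_t=\ell_t,\tag{6}$$
$$\|\ell_t\|_{C^m}\le C_me^{m\underline\lambda t/2},\qquad|\nabla^m\tau_t^\pm|\le C_m(J_t^\pm)^m\qquad(m\ge1).\tag{7}$$
*Moreover, $\|d\tau_t^\pm|_{E^0\oplus E^\mp}\|=o(J_t^\pm)$ uniformly as $t\to\infty$. The constants in (7) may depend on $\eta$.*

*Proof.* We treat the sign $+$ and drop it from the notation.

For (5), it suffices to bound the derivatives of $\varphi_n$ for integer $n$, in uniformly chosen charts along the orbit. The case $m=1$ is (4). For $m\ge2$, the chain rule and induction on $m$ give
$$D^m\varphi_{n+1}=d\varphi_1\cdot D^m\varphi_n+O(J_n^m).$$
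Iterating and using (4), we get
$$|D^m\varphi_n|\le C\sum_{i<n}\frac{J_n}{J_{i+1}}J_i^m\le CJ_n^m.$$

Extend $\lambda$ to a compactly supported Hölder function. Let $\ell_r$ be its mollification at scale $\epsilon e^{-\underline\lambda r/2}$. The first bound in (7) holds. For small $\epsilon$ we also have $\ell_r>0$ on $\mathcal N$ and $\int_0^\infty\sup_{\mathcal N}|\ell_r-\lambda|\,dr\le\eta$. Define
$$\tau_t=\int_0^t\ell_r\circ\varphi_{t-r}\,dr.$$
Then (6) holds. By (5),
$$|\nabla^m\tau_t|\le C\int_0^te^{m\underline\lambda r/2}J_{t-r}^m\,dr\le CJ_t^m.$$
For a unit vector $v\in E^0\oplus E^-$, (4) gives
$$|d\tau_t(v)|\le CJ_t\int_0^te^{-\underline\lambda r/2}e^{-\kappa(t-r)}\,dr=o(J_t).\qquad∎$$

Taking $\eta=1$, we see that $e^{-\tau_t^\pm}\asymp1/J_t^\pm$ has gradient bounded uniformly in $t$. Hence there are $c_0,C>0$ such that, whenever $B(q,r)\subset\mathcal N$ and $rJ_t^\pm(q)\le c_0$,
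$$J_t^\pm\asymp J_t^\pm(q)\ \text{ on }B(q,r),\qquad\varphi_{\pm t}B(q,r)\subset B\big(\varphi_{\pm t}q,\,CrJ_t^\pm(q)\big).\tag{8}$$

The following proposition is the main step.

**Proposition 8.** *Let $Z\subset\Sigma$ be compact, with $Z_\infty$ thin. There are $C,c>0$ and, for each $L\ge0$, an open set $V$ with $Z_L\subset V\subset\{|p|<\delta\}$, such that the following holds.*

*Let $f\in C_c^\infty(V)$ satisfy $0\le f\le\lambda$. Let $\tilde\lambda\in C_c^\infty(T^*M)$ be nonnegative, with $\tilde\lambda>(1+Ce^{-cL})\lambda$ on $\mathcal N$. Then there are real $z,g\in\mathcal S$, supported in $\mathcal N$, such that:*

1. *$\log(1/h)\,H_pz=2f-g$;*
2. *$|z|\le\frac12+o(1)$, and every blow-up of $z$ is constant;*
3. *every blow-up $B$ of $\tilde\lambda-g$ satisfies $B^W\ge0$.*

*Proof.* **Step 1: the set $V$.** There are $N_0,\epsilon_0>0$ such that every fast arc of length $N_0$ contains a point at distance at least $2\epsilon_0$ from $Z_\infty$. Otherwise the compactness in (H2) would produce a fast curve inside $Z_\infty$.

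The set $Q=\{\rho\in\mathcal N:d(\rho,Z_\infty)\ge\epsilon_0\}$ is compact and disjoint from $Z_\infty$. So it is disjoint from some $Z_{L_0}$. Put
$$V=\{|p|<\delta\}\setminus\bigcup_{|t|\le L-L_0}\varphi_t(Q),$$
where the union is empty if $L<L_0$. This set is open and contains $Z_L$.

**Step 2: the symbols.** Fix a smooth nonincreasing function $\chi$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put $\psi=-\chi'$ and $S=\frac12\log(1/h)$. Apply Lemma 7 with an $\eta\in(0,1]$ to be chosen in Step 5. Define
$$G^\pm=\int_0^\infty(f\circ\varphi_{\pm t})\,\chi(\tau_t^\pm-S)\,dt,\qquad g^\pm=\int_0^\infty(f\circ\varphi_{\pm t})\,\psi(\tau_t^\pm-S)\,\ell_t\,dt.$$
Since $p$ is conserved, these functions are supported in a fixed compact subset of $\{|p|<\delta\}$.

Apply $\partial_t\mp H_p$ to the first integrand, use (6), and integrate in $t$. This gives $\pm H_pG^\pm=g^\pm-f$. Therefore
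$$z=\frac{G^--G^+}{2S},\qquad g=g^++g^-$$
satisfy property 1.

The integrand of $G^\pm$ vanishes to infinite order unless $\log J_t^\pm\le S+2$. The integrand of $g^\pm$ vanishes to infinite order unless
$$|\log J_t^\pm-S|\le2.\tag{9}$$
Change variables to $s=\log J^\pm_t$, so that $ds=\lambda(\varphi_{\pm t}\rho)\,dt$. Using $f\le\lambda$, $\int\psi=1$ and (6), we find
$$0\le G^\pm\le S+2,\qquad0\le g^\pm\le(1+C_\psi\eta)\lambda+o(1),\tag{10}$$
where $C_\psi$ depends only on $\psi$.

By (5) and (7), the $m$-th derivatives of both integrands are $O((J_t^\pm)^m)$. For $m\ge1$, the integral of $(J_t^\pm)^m$ over $\{t:\log J_t^\pm\le S+2\}$ is $O(e^{mS})$. Hence
$$|\nabla^mG^\pm|+|\nabla^mg^\pm|\le C_mh^{-m/2}\qquad(m\ge1).$$
Thus $z,g^\pm\in\mathcal S$. Property 2 follows from (10) and $h^{1/2}|\nabla z|=O(1/S)$.

The times satisfying (9) form an interval of bounded length, and they tend to infinity uniformly as $h\to0$. So (4) and Lemma 7 also give
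$$\|dg^\pm|_{E^0\oplus E^\mp}\|=o(h^{-1/2}).\tag{11}$$

**Step 3: the blow-ups.** Consider a blow-up of $\tilde\lambda-g$ along $h_n\to0$ and $\rho_n\to\rho_\infty$. Pass to a subsequence along which $g^+$ and $g^-$ both have blow-ups. We may assume that $|p(\rho_\infty)|<\delta$, since otherwise both vanish.

By (11) and continuity of the splitting, the blow-up of $g^\pm$ depends only on the $E^\pm(\rho_\infty)$ component of $w$. It is therefore given by a function $g_\pm$ on $E^\pm(\rho_\infty)$. By (10),
$$0\le g_\pm\le(1+C_\psi\eta)\lambda(\rho_\infty).\tag{12}$$

**Step 4: porosity.** We claim that $\operatorname{supp}g_\pm$ is $\nu$-porous on lines on scales $[R^{-1},R]$, provided $R\ge1$, where
$$\log R=\underline\lambda(L-L_0)-C_2 .$$
The constants $\nu$ and $C_2$, and all other constants in this step, are independent of $L$, $f$, $\eta$ and the blow-up. We treat the sign $+$ and write $J=J^+$.

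Take a segment $\{y+se:0\le s\le r\}$ in $E^+(\rho_\infty)$, with $|e|=1$ and $R^{-1}\le r\le R$. Choose fast curves $\gamma_n$ with $\gamma_n(0)=\rho_n+h_n^{1/2}y$ and $\dot\gamma_n(0)\to e$. By the compactness in (H2),
$$\gamma_n(h_n^{1/2}s)=\rho_n+h_n^{1/2}(y+se+o(1)),\tag{13}$$
uniformly for $s\in[0,r]$.

Let $\Gamma_n=\gamma_n([0,h_n^{1/2}r])$. For large $n$, choose $t_n>0$ so that $\varphi_{t_n}\Gamma_n$ has length $N_0$. For $0\le t\le t_n$, the length of $\varphi_t\Gamma_n$ is at most $Ce^{-\underline\lambda(t_n-t)}$. Since $\lambda$ is Hölder, $\log J_{t_n}$ has bounded oscillation on $\Gamma_n$. By (H1), it follows that
$$J_{t_n}\asymp r^{-1}h_n^{-1/2}\quad\text{on }\Gamma_n.\tag{14}$$

By Step 1 there is a point $q_n=\gamma_n(h_n^{1/2}s_n)\in\Gamma_n$ with $d(\varphi_{t_n}q_n,Z_\infty)\ge2\epsilon_0$. Let $B_n=B(q_n,\nu rh_n^{1/2})$. If $\nu$ is a small enough constant, (8) shows that (14) also holds on $B_n$ and that $\varphi_{t_n}B_n\subset Q$.

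Suppose that $\rho\in B_n$ and that $t$ satisfies (9) at $\rho$. Then, for a suitable constant $C_2$,
$$\underline\lambda|t-t_n|\le|\log J_t(\rho)-\log J_{t_n}(\rho)|\le|\log r|+C_2\le\underline\lambda(L-L_0).$$
Thus $\varphi_t\rho\notin V$, and so $f(\varphi_t\rho)=0$. Hence $g^+=0$ on $B_n$.

Pass to a subsequence with $s_n\to s$. By (13), $g_+$ vanishes on the open ball of radius $\nu r$ centred at $y+se$. This proves the claim.

**Step 5: the uncertainty principle.** Choose linear symplectic coordinates $(x',x'',\xi',\xi'')$ on $T_{\rho_\infty}(T^*M)$ adapted to the splitting. Here $x'$ are orthonormal coordinates on $E^+$, $\xi'$ are the dual coordinates on $E^-$, and $(x'',\xi'')$ are coordinates on $E^0$. The coordinates $\xi'$ are uniformly bi-Lipschitz on $E^-$, so they change $\nu$ and $R$ only by bounded factors.

By the symplectic invariance of Weyl quantization [H, Theorem 18.5.9], the quantized blow-up of $g$ is unitarily equivalent to
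$$g_+(x')+g_-(D_{x'}).$$
By (12), Step 4 and Lemma 6, this operator is at most
$$(1+C_\psi\eta)(1+Ce^{-cL})\lambda(\rho_\infty),$$
with $C,c>0$ independent of $L,f,\eta$. For bounded $L$, the same bound follows from (12) alone after increasing $C$.

Choose $\eta$ so small that $(1+C_\psi\eta)(1+Ce^{-cL})\lambda\le\tilde\lambda$ on $\mathcal N$. This proves property 3. ∎

## 5. Proof of Theorem 2

Write $\langle b\rangle_n=\langle\operatorname{Op}(b)u_n,u_n\rangle$, with $h=h_n$. Fix $\zeta\in C_c^\infty(T^*M;[0,1])$ equal to $1$ on $\mathcal N$. By the standard calculus, $\operatorname{Op}(\zeta)\le1+o(1)$ and $\langle\zeta\rangle_n\to1$.

### The commutator inequality

Take $f,\tilde\lambda,z,g$ as in Proposition 8. Let $F$ be smooth near $[-\frac12,\frac12]$, with $F(0)=0$ and $F'>0$. Put
$$b=F(z)\in\mathcal S,\qquad y_n=\|\operatorname{Op}(b)u_n\|.$$
The sequence $y_n$ is bounded.

All blow-ups of $\begin{pmatrix}b^2&b\\ b&\zeta\end{pmatrix}$ are constant nonnegative matrices. Apply Lemma 5 and test on the vector $(u_n,-\operatorname{Op}(b)u_n)$. This gives
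$$y_n^2\le\langle b^2\rangle_n+o(1).\tag{15}$$

By properties 2 and 3, Lemma 5 applies to $F'(z)(\tilde\lambda-g)$. By property 1, $\log(1/h)H_pb=F'(z)(2f-g)$. Using Lemma 4 and $h^{1/2}\log(1/h)\to0$, we obtain
$$\begin{aligned}\langle F'(z)(2f-\tilde\lambda)\rangle_n&\le\langle F'(z)(2f-g)\rangle_n+o(1)\\&=\frac{\log(1/h_n)}{h_n}\big\langle i[P,\operatorname{Op}(b)]u_n,u_n\big\rangle+o(1)\\&\le2\sigma y_n+o(1).\end{aligned}\tag{16}$$

### Part (a)

Take $F(s)=s$. Lemma 5 applies to $\zeta/4-z^2$, so (15) gives $y_n\le\frac12+o(1)$. Then (16) yields
$$2\int f\,d\mu\le\int\tilde\lambda\,d\mu+\sigma.$$
We can choose $f$ arbitrarily close to $\lambda$ on $Z_L$, and $\tilde\lambda$ arbitrarily close to $(1+Ce^{-cL})\lambda$ on $\mathcal N$. This proves the stated inequality. For thin $K$, take $Z=K$ and let $L\to\infty$.

### Part (b)

Fix $0<\lambda_*<\lambda_{\min}(K)$. Replacing $\lambda$ by $T^{-1}\int_0^T\lambda\circ\varphi_t\,dt$ changes $\log J_t^\pm$ by a bounded amount, so it preserves (H1). For large $T$ this average exceeds $\lambda_*$ everywhere on $K$. Otherwise a limit of orbit averages would be an invariant probability measure on $K$ against which $\lambda$ integrates to at most $\lambda_*$. We may therefore assume that $\lambda>\lambda_*$ on $K$.

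Apply Proposition 8 with $Z=K$ and $L$ large. Choose $f$ and $\tilde\lambda$ so that $2f-\tilde\lambda>\lambda_*$ near $K$. Fix $0<\alpha<\pi$ and take
$$F(s)=\tan(\alpha s),\qquad\text{so that}\qquad F'(z)=\alpha(1+b^2).$$

There is a fixed $q\in C_c^\infty(T^*M)$, vanishing on $K$, such that for small $h$
$$F'(z)(2f-\tilde\lambda-\lambda_*\zeta)+q\ge0.$$
This symbol has constant blow-ups, so Lemma 5 applies to it. Since $\mu(K)=1$, we have $\langle q\rangle_n\to0$. Also $F'(z)\zeta=\alpha(\zeta+b^2)$. Combining these facts with (15) and (16) gives
$$\alpha\lambda_*(1+y_n^2)\le2\sigma y_n+o(1)\le\sigma(1+y_n^2)+o(1).$$
Hence $\sigma\ge\alpha\lambda_*$. Let $\alpha\to\pi$ and $\lambda_*\to\lambda_{\min}(K)$.

### Part (c)

Suppose that the estimate fails for every $C$ and $h_0$. Then there are $h_n\to0$ and normalized $u_n$ with $\|\operatorname{Op}_{h_n}(a)u_n\|\to0$ and width $\sigma\le1/C_1$. Pass to a subsequence with semiclassical measure $\mu$.

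We have $\int|a|^2d\mu=0$. Since $\operatorname{supp}\mu$ is invariant, it follows that $\mu(K_a)=1$. Part (b) now gives
$$1/C_1\ge\sigma\ge\pi\lambda_{\min}(K_a),$$
which contradicts the choice of $C_1$. ∎
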